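# Beyond the Weyl bound for Dedekind zeta functions and Hecke L-functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every number field $K$ of degree $n$ we prove $\zeta_K(\frac12+it)\ll(1+|t|)^{13n/84+\varepsilon}$, improving Heath-Brown's exponent $n/6$ of 1988. The bound extends to all Hecke characters, uniformly in the archimedean conductor. We also improve the error term in Landau's ideal theorem for every $n\ge10$. For large $n$ the saving in the exponent rises from order $n^{-1}$ to order $n^{-2/3}$.

## 1. Introduction

### Previous results

Let $K$ be a number field of degree $n$. Heath-Brown [HB1] proved the Weyl-type bound
$$\zeta_K(\tfrac12+it)\ll_{K,\varepsilon}(1+|t|)^{n/6+\varepsilon}.$$
Kaufman [Ka] and Söhne [So] obtained bounds of this strength for Hecke $L$-functions. In terms of the full analytic conductor, Wu [Wu] proved a Burgess-type bound over every field. Balkanova, Frolenkov and Wu [BFW] reached the exponent $1/6$ for cube-free characters of totally real fields.

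Over $\mathbb Q$, Bourgain [Bo] obtained the exponent $13/84$. Sub-Weyl bounds for $\zeta_K$ follow when it factors suitably, for example when $K$ is abelian. For a general field, $n/6$ has to my knowledge remained the record.

In the ideal theorem
$$\#\{\mathfrak a:\mathrm N\mathfrak a\le x\}=\kappa_Kx+O_{K,\varepsilon}(x^{1-\delta+\varepsilon}),\tag{1}$$
Landau obtained $\delta=2/(n+1)$. For general fields with $n\ge10$, the best values I know are $4/(2n+1)$, due to Bordellès [Br], and $3/(n+6)$, due to Lao [La].

### New results

Put $d_v=[K_v:\mathbb R]$ for $v\mid\infty$. A unitary Hecke character has components $\chi_v(x)=(x/|x|)^{m_v}|x|^{id_vt_v}$, where $m_v\in\{0,1\}$ at real places. Put
$$C_\infty(\chi)=\prod_{v\mid\infty}(1+|m_v|+|t_v|)^{d_v}.$$

**Theorem 1.** *For every number field $K$ and every unitary Hecke character $\chi$ of conductor $\mathfrak f$,*
$$L(\tfrac12,\chi)\ll_{K,\mathfrak f,\varepsilon}C_\infty(\chi)^{13/84+\varepsilon}.$$
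*In particular, $\zeta_K(\frac12+it)\ll_{K,\varepsilon}(1+|t|)^{13n/84+\varepsilon}$.*

**Theorem 2.** *For fixed $\frac12\le\sigma<1$,*
$$\zeta_K(\sigma+it)\ll_{K,\sigma,\varepsilon}(1+|t|)^{n(1-\sigma)^{3/2}+\varepsilon}.$$

Vinogradov's method was applied to $\zeta_K$ by Mitsui [Mi] and by Sokolovskii. The point of Theorem 2 is the linear dependence on $n$.

**Corollary 3.** *For $n\ge2$, formula (1) holds with*
$$\delta=\max\Big(\frac{42}{13n+84},\ \frac1{2n^{2/3}}\Big).$$

### Method

We start from the strategy that Hough and Lee [HL] use for twisted Shintani zeta functions. One unfolds an approximate functional equation into a smooth sum over the lattice of a prehomogeneous vector space. One then finds cancellation on small boxes, where the logarithm of the invariant is nearly a polynomial. We apply this to $K^\times$ acting on $K$, for which the invariant is the norm and the automorphic twists are Hecke characters. For this space the passage to lattice sums is already in [HB1].

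To get below $1/6$ we estimate the boxes together, by the method of Bombieri and Iwaniec [BI] with refinements from Huxley's book [Hu] and from [Bo]. The work lies in carrying this out over an arbitrary field. We need exponent pairs for unbalanced boxes (§3), a twelfth moment over $K$ (§4), and a count of coincidences that allows unbalanced matrices (§6).

Apart from textbook facts, we quote only the decoupling inequality (D) in §4 and, for Theorem 2, the mean value theorem (W) in §7.

## 2. Notation and reduction to lattice sums

Let $V=\prod_{v\mid\infty}K_v$. For $x\in V$ write
$$|x|=(|x_v|)_v,\qquad [x]=\prod_v|x_v|^{d_v}.$$
A *size* is a vector of positive reals, viewed in $V$. A positive number is a constant size. **Operations, functions, inequalities and $O$-terms on $V$ are taken place by place.** Holomorphic functions at real places are real on the real axis.

A *weight* is a product $\prod_v w_v(z_v)$ of smooth functions with bounded support, each of whose derivatives is bounded independently of the varying parameters.

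Fix an algebraic integer $\vartheta$ generating $K$, with minimal polynomial $g$. Put
$$\mathcal O=\mathbb Z[\vartheta],\qquad \psi(x)=e^{2\pi i\operatorname{Tr}(x/g'(\vartheta))}=\prod_v\psi_v(x_v).$$
The lattice $\mathcal O$ is self-dual for the pairing $\psi(xy)$. We give $V/\mathcal O$ volume $1$.

Nonzero $x\in\mathcal O$ have $[x]\ge1$. For each size $X$ there is a unit $u$ with $|u|X\asymp[X]^{1/n}$. We use the following consequences freely.

* Any box $|x-x_0|\le X$ contains $O(1+[X])$ points of $\mathcal O$.
* The box $|x|\le X$ contains $\gg[X]$ points, of which $O([X])$ are nonzero.
* Its nonzero points lie in $O([X]^\varepsilon)$ dyadic classes $|x|\asymp X'$.

Fix a sufficiently small $r_0>0$ and then a sufficiently large $T_0$. Constants in $O(r_0)$ are independent of $r_0$. We study
$$S=\sum_{x\in\beta+\mathcal O}w(x/\omega-1)\,\psi(f(x)),\qquad f(x)=\tau\log(x/\omega).\tag{2}$$
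Here $\beta,\tau,\omega\in V$, the weight $w$ is supported in $|z|\le r_0$, and
$$T=|\tau|\ge T_0,\qquad |\omega|\asymp M=T^\alpha$$
for a real number $\alpha$. We write $A\lessapprox B$ for $A\ll[T]^{O(\varepsilon)}B$.

**Lemma 4.** *For fixed $\frac12\le\sigma<1$,*
$$L(\sigma,\chi)\lessapprox1+\sup\,[M]^{-\sigma}|S|,$$
*where the supremum is over sums (2) with $T_v\asymp1+|m_v|+|t_v|$ and $0\le\alpha\le\frac12+\varepsilon$.*

*Proof.* Apply the approximate functional equation [IK, Theorem 5.3 and Proposition 5.4] and a dyadic partition. Up to $O(1)$, this leaves smooth sums of $\chi$ or $\bar\chi$ over ideals of norm $\asymp X\ll C_\infty^{1/2+\varepsilon}$, each with a factor $O(X^{-\sigma})$. For the dual sum we use $C_\infty^{1/2-\sigma}X^{\sigma-1}\lessapprox X^{-\sigma}$.

The ideals in one class are $x\mathfrak b^{-1}$, where $x$ runs over the nonzero elements of a fixed ideal $\mathfrak b$ prime to $\mathfrak f$, modulo units. Insert
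$$1=\int_{V^\times}w_0(x/\omega-1)\,d^\times\omega$$
for a suitable fixed weight $w_0$, and unfold. Now $x$ runs over $\mathfrak b$, while $\omega$ runs over a subset of $V^\times/\mathcal O_K^\times$ of bounded measure with $[\omega]\asymp X$.

Split $\mathfrak b$ into finitely many cosets of an integer multiple of $\mathcal O$ on which the finite part of $\chi$ is constant, and rescale. Mellin inversion separates the variables in the norm cutoff.

Near $1$ we have $\chi_v(x)=\psi_v(\tau_v\log x)$ with $1+|\tau_v|\asymp1+|m_v|+|t_v|$. If $|\tau_v|<T_0$, replace $\tau_v$ by $T_0$ and absorb the difference in the weight. Finally, choose $\alpha$ with $[T]^\alpha\asymp X$, and choose the representative $\omega$ with $|\omega|\asymp T^\alpha$. ∎

## 3. Exponent pairs over $K$

At some places the phase may oscillate only boundedly, so the tails in stationary phase cannot be discarded. The next lemma gives them the same shape as the main term.

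**Lemma 5.** *Fix a place $v$ and $0<\rho\le r/4$. Let $\phi$ be holomorphic on $|z|<r$, with $\phi(0)=\phi'(0)=0$ and $|\phi''-1|\le\frac1{10}$. For $|u|<0.9r$ put $\phi^*(u)=\phi(z_u)-uz_u$, where $\phi'(z_u)=u$. If $w$ is a weight supported in $|z|\le\rho$ and $|\lambda|\ge1$, then for all $u\in K_v$,*
$$\int w(z)\psi_v\big(\lambda(\phi(z)-uz)\big)dz=|\lambda|^{-d_v/2}\sum_j\frac{w_j(u-j)}{(1+|j|)^3}\,\psi_v\big(\lambda\phi^*(u-j)\big).$$
*Here $j$ runs over a fixed lattice in $K_v$, and the $w_j$ are weights supported in $|u|\le3\rho$, uniformly in $j$.*

*Proof.* Rouché's theorem gives a unique $z_u$. Call the integral $I(u)$.

For $|u|\le3\rho$, substitute $\zeta^2/2=\phi(z)-uz-\phi^*(u)$. This is a holomorphic change of variable with $|d\zeta/dz-1|<\frac12$. The Fourier transform of $\psi_v(\lambda\zeta^2/2)$ has constant modulus $\asymp|\lambda|^{-d_v/2}$. By Parseval, $|\lambda|^{d_v/2}\psi_v(-\lambda\phi^*(u))I(u)$ therefore has bounded derivatives. A cutoff equal to $1$ on $|u|\le2\rho$ gives a term with $j=0$.

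For $|u|\ge2\rho$, integration by parts shows that $I$ and its derivatives are $O_A((|\lambda|(1+|u|))^{-A})$. Split the remaining part of $I$ by a partition of unity along a fine lattice. Divide the piece at $j$ by $|\lambda|^{-d_v/2}(1+|j|)^{-3}\psi_v(\lambda\phi^*(u-j))$. The rapid decay makes the quotient a weight. ∎

**Proposition 6.** *Let $(k,l)$ be obtained from $(0,1)$ by van der Corput's operations*
$$A(k,l)=\Big(\frac k{2k+2},\frac{k+l+1}{2k+2}\Big),\qquad B(k,l)=(l-\tfrac12,k+\tfrac12).$$
*Given $s>1$ and $0<r\le\frac12$, there are $\eta,\rho>0$ with the following property. Suppose each $\phi_v$ is holomorphic on $|z|<r$ with $|\phi_v''-(1+z)^{-s}|\le\eta$, and $w$ is a weight supported in $|z|\le\rho$. Let $x_0,\theta,\lambda,\omega\in V$, with $X=[\omega]\gg1$ and $Z=[\max(1,|\lambda|)]$. Then*
$$\Sigma:=\sum_{m\in\mathcal O}w\Big(\frac{m-x_0}\omega\Big)\psi\Big(\lambda\phi\Big(\frac{m-x_0}\omega\Big)+\theta m\Big)\ll(XZ)^\varepsilon\big(Z^kX^{l-k}+XZ^{-1/2}\big).$$

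*Proof.* All these pairs satisfy $0\le k\le\frac12\le l\le1$. The pair $(0,1)$ is trivial, and we argue by induction.

We may assume $X\ge1$ and $\phi(0)=\phi'(0)=0$. We may also assume $|\lambda|\ge1$, since bounded phases can be absorbed in $w$. Shrink $r,\eta,\rho$ so that Lemma 5 applies.

Poisson summation and Lemma 5 express $\Sigma$ as $XZ^{-1/2}$ times a combination, with summable coefficients, of sums of the same form. These have $X^*\asymp Z/X$, $Z^*\asymp Z$, and phase function
$$\tilde\phi(u)=-(s-1)^2\phi^*\big(-u/(s-1)\big).$$
Estimating them trivially gives
$$\Sigma\ll Z^{1/2}+XZ^{-1/2}.\tag{3}$$
We may therefore assume $Z\ge X$.

*Operation B.* As $\eta\to0$, $\tilde\phi''$ tends uniformly to $(1+u)^{-s/(s-1)}$ near $0$. Apply the result for $(k,l)$ to the dual sums. Up to $(XZ)^\varepsilon$ it gives $\Sigma\ll Z^{l-1/2}X^{k+1-l}+1$, as required.

*Operation A.* Define $H$ by $H^{k+1}=X^{2k+1-l}Z^{-k}$. It suffices to show $|\Sigma|^2\ll(XZ)^\varepsilon X^2/H$. This is trivial if $H\le1$, and it follows from (3) if $ZH\le X^2$. Otherwise
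$$X/H=(ZH/X)^kX^{l-k}\ge X^l\ge X^{1/2},\tag{4}$$
and $H/X=Z^{-\kappa}$ for some $0\le\kappa\le1$.

Average over the $\asymp H$ shifts $h\in\mathcal O$ with $|h|\le c|\omega||\lambda|^{-\kappa}$, where $c$ is a small constant. Cauchy's inequality gives
$$|\Sigma|^2\ll\frac XH\Big(X+\sum_{h\ne0}|\Sigma_h|\Big),$$
with $h$ in the doubled box.

The differenced sum $\Sigma_h$ has parameter $-s\lambda h/\omega$ and phase function $(\phi(z+h/\omega)-\phi(z))/(-sh/\omega)$. For small $c$ and $\eta$ it satisfies the hypotheses with $s+1$ and $r/2$. Our choice of box gives
$$Z[h]/X\ll Z_h\ll ZH/X.$$
Also $\sum_{h\ne0}[h]^{-1/2}\ll H^{1/2+\varepsilon}$. The result for $(k,l)$ now gives
$$|\Sigma|^2\ll(XZ)^\varepsilon\big(X^2/H+X^2(X/ZH)^{1/2}\big).$$
The last term in parentheses is at most $X^{3/2}$, which is at most $X^2/H$ by (4). ∎

We shall use $(\frac16,\frac23)=AB(0,1)$ and $(\frac19,\frac{13}{18})=ABA^2B(0,1)$.

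## 4. A twelfth moment

A *cell* in $K_v$ is a half-open interval or square whose side is a power of $2$. We quote the following decoupling inequality.

**(D)** *Partition a cell of side $\Delta\le1$, lying in a fixed bounded set, into cells $J$ of side $\delta$. Let $F_J$ be Schwartz functions on $K_v^2$ with Fourier support within $O(\delta^2)$ of $\{(z,z^2):z\in J\}$. Then*
$$\Big\|\sum F_J\Big\|_6^6\ll(\Delta/\delta)^{2d_v+\varepsilon}\sum\|F_J\|_6^6.$$

Parabolic rescaling reduces this to $\Delta=1$. For real $v$ it is then [BD1, Theorem 1.1] with Hölder's inequality. For complex $v$ it is [BD2, Theorem 1.2 and §3] for the surface $(x,y,x^2-y^2,2xy)$.

The next lemma is a form of Bourgain's bilinear decoupling [Bo].

**Lemma 7.** *Let $I,I'\subset V$ be products of cells of sides $\Delta\le1$, partitioned into boxes $J,J'$ of sides $\delta$. Let $\Phi_1:I\to V^4$ and $\Phi_2:I'\to V^4$ be holomorphic at each place, with bounded derivatives. At each place, assume that either $\Delta_v\ll\delta_v$ or*
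$$\big|\det\big(\Phi_1'(z),\Phi_1''(z),\Phi_2'(z'),\Phi_2''(z')\big)\big|\gg1\qquad(z\in I_v,\ z'\in I'_v).\tag{5}$$
*Fix a finite subset of $V$ and sizes $\mathbf e=(e_1,\dots,e_4)$ with $e_i\ll\delta^2$. Let $\mathcal N(I,I';\mathbf e)$ count the solutions of*
$$\Big|\sum_{i=1}^6(-1)^i\big(\Phi_1(z_i)+\Phi_2(z_i')\big)\Big|\le\mathbf e$$
*with $z_i\in I$ and $z_i'\in I'$ taken from that subset. Then*
$$\mathcal N(I,I';\mathbf e)\ll[\delta]^{-\varepsilon}[\Delta/\delta]^6\max_{J,J'}\mathcal N(J,J';6\mathbf e).$$

*Proof.* Choose a Schwartz function $\Omega$ on $V^4$ whose Fourier transform is even, supported in the unit box, and positive inside it. Put
$$F_{J,J'}(y)=\Omega(e_1y_1,\dots,e_4y_4)\sum_{z\in J,\,z'\in J'}\psi\big(y\cdot(\Phi_1(z)+\Phi_2(z'))\big).$$
With $\varpi=\prod[e_i]$, expanding the sixth powers gives
$$\mathcal N(I,I';\mathbf e)\ll\varpi\Big\|\sum F_{J,J'}\Big\|_6^6,\qquad\varpi\|F_{J,J'}\|_6^6\ll\mathcal N(J,J';6\mathbf e).$$
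There are $[\Delta/\delta]^2$ pairs $(J,J')$. It therefore suffices to prove
$$\Big\|\sum F_{J,J'}\Big\|_6^6\ll[\delta]^{-\varepsilon}[\Delta/\delta]^4\sum\|F_{J,J'}\|_6^6.$$

By Fubini we may treat one place at a time. If $\Delta_v\ll\delta_v$, use Hölder's inequality. Otherwise, suppose we have reached a pair of cells of side $a$, and let $a'\asymp\max(a^{3/2},\delta_v)$. By Taylor's theorem and (5), an affine change of frequency variables places the Fourier support within $O(a'^2)$ of the surface $(u,u^2,u',u'^2)$. Here $u,u'$ are measured from the centres of the two cells. Two applications of (D) pass to side $a'$ at a cost $O((a/a')^{4d_v+\varepsilon})$. We reach $\delta_v$ in $O(\log\log(10/\delta_v))$ steps, so the accumulated constants are $O(\delta_v^{-\varepsilon})$. ∎

**Proposition 8.** *Let $L\in V$ with $|L|\ge1$, and let $|c_h|\le1$. Write $t=h/L$ and*
$$E(x)=\sum_{h\in\mathcal O,\ |t-1|\le1/5}c_h\,\psi(x_1h+x_2h^2+x_3t^{3/2}+x_4t^{1/2}).$$
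*Then*
$$\int_{(V/\mathcal O)^2}\int_{|x_3|\ll|L|^2}\int_{|x_4|\ll|L|}|E|^{12}\ll[L]^{9+\varepsilon}.$$

*Proof.* **Step 1: reduction to separated boxes.** We use a version of the Bourgain–Guth argument in which each place has its own scale.

Fix a large power of two $G$. At each place start with the cell of side $\frac12$ centred at $1$, and subdivide repeatedly by the factor $G$. For a product $Q$ of such cells, with sides $\rho$, let $E_Q$ be the part of $E$ with $t\in Q$. Call $v$ *active* if $|L_v|\rho_v>G$. We subdivide only at active places, so $\Lambda:=|L|\rho\ge\frac12$.

The *children* of $Q$ are obtained by subdividing once at every active place. Two children are *separated* if their cells do not touch at any active place. If $Q$ has an active place, then
$$|E_Q|\le10^n\max_{Q'}|E_{Q'}|+G^n\max_{I,I'\text{ separated}}|E_IE_{I'}|^{1/2},\tag{6}$$
where $Q'$ runs over boxes obtained by subdividing once at a nonempty set of active places.

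To see this, take the child $I$ with $|E_I|$ largest. The children separated from $I$ give the second term. By inclusion–exclusion, the indicator of the union of the others is a signed sum of at most $10^n$ indicators of boxes $Q'$.

Iterating (6) takes at most $\log[L]/\log G$ steps. A box with no active place contains $O_G(1)$ terms. For $G$ large in terms of $\varepsilon$ we obtain
$$|E|^{12}\ll[L]^\varepsilon\Big(1+\sum_Q\sum_{I,I'\text{ separated}}|E_IE_{I'}|^6\Big).\tag{7}$$

**Step 2: rescaling.** Fix $Q$, with centre $t_0$, and write $t=t_0+\rho z$. Let $\mathcal R$ denote the remainder after the quadratic Taylor polynomial at $t_0$. Put
$$\phi_3=\rho^{-3}\mathcal R(t^{3/2}),\qquad\phi_4=\rho^{-4}\mathcal R(t^{1/2}+t^{3/2}/t_0),\qquad\Phi=(z,z^2,\phi_3,\phi_4).$$
The third derivative of $t^{1/2}+t^{3/2}/t_0$ vanishes at $t_0$. Hence $\Phi$ has bounded derivatives in $z$.

With $u=t^{1/2}$, the curve $(t,t^2,t^{3/2},t^{1/2})$ is a permutation of $(u,u^2,u^3,u^4)$. For the latter curve the determinant in (5) is $24(u-u')^4$. Passing to the variable $z$ multiplies its modulus by $\asymp\rho^6$, and passing to $\Phi$ multiplies it by $\rho^{-10}$. So for $\Phi_1=\Phi_2=\Phi$ it is $\asymp|z-z'|^4$, and (5) holds at active places.

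Put $y_3=\rho^3(x_3-x_4/t_0)$ and $y_4=\rho^4x_4$. Then $x_3t^{3/2}+x_4t^{1/2}$ equals $y_3\phi_3+y_4\phi_4$ plus a quadratic polynomial in $h$, which we absorb by translating $x_1,x_2$. Moreover $y_3=O(\Lambda^2)$ and $y_4=O(\Lambda)$.

Majorize this range of $(y_3,y_4)$ by a nonnegative function with small Fourier support, and expand. For a small constant $c$, depending on $G$, we get
$$\int|E_IE_{I'}|^6\ll[\rho]^{-7}[\Lambda]^3\,\mathcal N(I,I';\mathbf e),\qquad\mathbf e=c(\Lambda^{-1},\Lambda^{-2},\Lambda^{-2},\Lambda^{-1}).\tag{8}$$
The points being counted are $z=(h-Lt_0)/(L\rho)$, and $I,I'$ are now viewed in the variable $z$.

**Step 3: two decouplings.** Lemma 7 with $\delta\asymp c\Lambda^{-1/2}$ gives
$$\mathcal N(I,I';\mathbf e)\ll[\Lambda]^{3+\varepsilon}\max\mathcal N(J,J';6\mathbf e).$$
For a solution counted on the right, put $s=\sum(-1)^iz_i$ and $s'=\sum(-1)^iz_i'$.

At an active place, Taylor expansion about the centres of $J,J'$, together with (5), gives $s,s'=O_G(c/\Lambda+\delta^3)=O_G(c/\Lambda)$. At an inactive place, $s,s'=O(\delta)=O_G(c/\Lambda)$. But $L\rho s$ and $L\rho s'$ lie in $\mathcal O$. For small $c$ it follows that $s=s'=0$.

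These solutions are therefore also counted by the system with
$$\Phi_1(z)=(z,0,z^2,\phi_3(z)),\qquad\Phi_2(z')=(0,z',z'^2,\phi_3(z')),$$
and all four tolerances equal to $6c\Lambda^{-2}$. Its determinant has modulus $2|\phi_3''(z)-\phi_3''(z')|\asymp|z-z'|$.

Apply Lemma 7 again, down to sides $\asymp c\Lambda^{-1}$. This costs another factor $[\Lambda]^{3+\varepsilon}$, and each final box contains $O(1)$ points. Hence $\mathcal N(I,I';\mathbf e)\ll[\Lambda]^{6+\varepsilon}$.

Thus (8) is $O([L]^{9+\varepsilon}[\rho]^2)$. There are $O([\rho]^{-1})$ boxes $Q$ of each shape, and $\sum_\rho[\rho]\ll1$. Integrating (7) completes the proof. ∎

## 5. A large sieve and an approximation lemma

Let $|L|\ge1$. For $x\in(V/\mathcal O)^r\times V^{r'}$ put
$$\langle x,h\rangle=\sum_{i\le r}x_ih^i+\sum_{i>r}x_ig_i(h/L),$$
where the $g_i$ are fixed and holomorphic on $|t-1|<1$. For a small constant $c$, let $\mathcal U$ be the box with $|x_i|\le c|L|^{-i}$ for $i\le r$ and $|x_i|\le c$ for $i>r$. The following form of the double large sieve is modelled on [HB2].

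**Lemma 9.** *For $y$ in a finite set $\mathcal Y$, let $x(y)$ be a point and let $w_y$ be a weight supported in $|t-1|\le\frac15$. Let $\mathcal B$ be the number of pairs with $x(y)-x(y')\in\mathcal U-\mathcal U$. Let $\mathcal D$ contain every $x(y)+\mathcal U$. Then for $p\ge2$,*
$$\Big(\sum_y\Big|\sum_hw_y(h/L)\psi\langle x(y),h\rangle\Big|\Big)^p\ll\frac{(\#\mathcal Y)^{p-2}\mathcal B}{\operatorname{vol}\mathcal U}\sup_{|c_h|\le1}\int_{\mathcal D}\Big|\sum_{|h/L-1|\le1/5}c_h\psi\langle x,h\rangle\Big|^pdx.$$

*Proof.* For $u\in\mathcal U$, the function $w_y(t)\psi(-\langle u,Lt\rangle)$ is a weight. Its Fourier transform is bounded by a fixed integrable function $\Omega(\theta)$. So the sum attached to $y$ is at most $\int\Omega(\theta)|E_\theta(x(y)+u)|\,d\theta$, where $E_\theta$ has coefficients $c_h=\psi(\theta h/L)$.

Average over $u$ and sum over $y$. With $\nu=\sum_y1_{x(y)+\mathcal U}$, the result is $\ll(\operatorname{vol}\mathcal U)^{-1}\sup_\theta\int\nu|E_\theta|$. Now apply Hölder's inequality, using $\int\nu=\#\mathcal Y\operatorname{vol}\mathcal U$ and $\int\nu^2\le\mathcal B\operatorname{vol}\mathcal U$. ∎

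The next lemma supplies reduced fractions without any assumption on the class number. Given a size $R$ and $\theta\in V$, let $1/Y(\theta)$ be the least sup-norm of a nonzero vector in the unimodular lattice
$$\{(q/R,\ R(q\theta-a)):a,q\in\mathcal O\}\subset V^2.$$

**Lemma 10.** *We have $Y(\theta)\gg1$. There is a constant $C_0=C_0(K,r_0)$ such that for every real $Y\ge C_0Y(\theta)$ there are $a,q\in\mathcal O$ with*
$$2a\mathcal O+q\mathcal O=\mathcal O,\qquad q=RY(1+O(r_0)),\qquad a/q=\theta+O(r_0R^{-2}).$$

*Proof.* The lattice is an $\mathcal O$-module. So its first $n$ successive minima are comparable, and so are its last $n$. By Minkowski's second theorem the last $n$ are $\asymp Y(\theta)$. This gives $Y(\theta)\gg1$, and the covering radius is $O(Y(\theta))$.

Choose a shortest vector $e_1$ and a vector $e_2\notin Ke_1$ of length $O(Y(\theta))$. Then $\det(e_1,e_2)$ is a bounded nonzero element of $\mathcal O$. Fix a positive integer $m_0$ divisible by $2\cdot n!$ and by the norms of all such elements.

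Put $Z=Y/Y(\theta)$. Choose a lattice vector $e$ within $O(Y(\theta))$ of $(Y,0)$ whose coordinates satisfy $(a,q)\equiv(0,1)\pmod{m_0}$. Adding $m_0e_2$ if necessary, we have $0\ne\det(e_1,e)=O(Z)$.

Suppose a maximal ideal $\mathfrak p$, lying over $p$, contains both coordinates $a,q$ of $e+km_0e_1$, where $k\in\mathbb Z$. Then $\mathfrak p$ contains $\det(e_1,e)$ but not $m_0$. So it does not contain both coordinates of $e_1$, and it determines $k$ modulo $p$.

We must therefore avoid at most $n$ classes modulo each of $\nu$ primes $p>n$, all dividing a nonzero integer of size $O(Z^n)$. Inclusion–exclusion gives an admissible $k\ll(n+1)^{2\nu}\ll Z^{1/2}$. The resulting vector lies within $O(YZ^{-1/2})$ of $(Y,0)$ and has $q\equiv1\pmod2$. Taking $C_0$ large proves the lemma. ∎

## 6. Proof of Theorem 1

By Lemma 4 it suffices to prove
$$|S|\lessapprox[M]^{1/2}[T]^{13/84}.\tag{9}$$
Proposition 6, with $\phi=-\log(1+z)$ and the pair $(\frac19,\frac{13}{18})$, gives $|S|\lessapprox[M]^{1/2}[T]^{(1+\alpha)/9}$. This proves (9) for $\alpha\le\frac{11}{28}$.

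From now on $\frac{11}{28}\le\alpha\le\frac12+\varepsilon$. Define the sizes
$$W=T^{\max(2/7,\,(1-\alpha)/2)},\quad N=\frac MW,\quad H=\Big(\frac T{W^3}\Big)^{1/2},\quad R=\frac NH,\quad P=\frac T{M^2}.$$
They satisfy
$$W=PR^2,\qquad\frac T{M^3}=\frac{H^2}{N^3}=\frac1{NR^2},\qquad T\le W^4,\qquad R\ge H\ge T^{5/112}.$$
We distinguish two ranges.

* *Upper range, $\alpha\ge\frac37$.* Here $W=H^4$ and $T^{-2\varepsilon}\le P\le H^2$.
* *Lower range, $\alpha<\frac37$.* Here $R=H$, $N=H^2\ge M^{1/7}$, $W=PN$ and $P=W^2/M\ge1$.

### 6.1. Small boxes and fractions

Use a smooth partition of unity to write $S=\sum_yS_y$. Here $y$ runs over $O([W])$ points of a product grid of mesh $\asymp N$, and $S_y$ is supported on $|x-y|\le r_0N$.

Put $F=f''/2=-\tau/(2x^2)$. Near $\omega$ it is injective, with $|F|\asymp P$ and $|F'|\asymp1/(NR^2)$. Let $\theta_y=F(y-N)$. Assign to $y$ the least power of two $Y\ge\max(1,C_0Y(\theta_y))$. The set $\mathcal Y$ of points with a given $Y$ satisfies
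$$\#\mathcal Y\lessapprox[W]Y^{-2n}.\tag{10}$$

To prove this we may assume that $Y$ is large. The boxes $|\theta-\theta_y|\le R^{-2}$ overlap boundedly and lie in $|\theta|\ll P$. For $y\in\mathcal Y$, every point of the box satisfies $q\theta\in\mathcal O+O(1/(RY))$ for some nonzero $q=O(R/Y)$ in $\mathcal O$. Multiplication by $q$ preserves measure on $V/\mathcal O$. So these points have total measure $\ll[1+P][R/Y][RY]^{-1}$. Dividing by $[R]^{-2}$ gives (10).

Fix $Y$. For $y\in\mathcal Y$, take $a,q$ from Lemma 10 applied to $\theta_y$. Choose $\bar a\in\mathcal O$ with $4a\bar a\equiv1\pmod q$. Define $\xi=y-N+O(r_0N)$ by $F(\xi)=a/q$, and put
$$\mu=\frac\tau{3\xi^3},\qquad\ell=f'(\xi)-\frac{2a}q(\xi-\beta),\qquad L=\frac{\tau RYN^2}{\omega^3},\qquad N_y=\Big(\frac L{3\mu q}\Big)^{1/2}.$$
Then $N_y=N(1+O(r_0))$. The element $L$ is independent of $y$, and $|L|\asymp HY$.

### 6.2. Poisson summation

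Write $x=m+\beta=\xi+N_y(1+z)$, so that $z=O(r_0)$ on the support of $S_y$. Up to a constant,
$$f(x)=\frac aqm^2+\ell m+\mu(x-\xi)^3+\text{remainder}.$$
Since $T\le W^4$, the remainder has bounded derivatives in $z$. We absorb it in a weight $w_1(z)$.

Completing the square gives
$$\sum_{m\bmod q}\psi\big((am^2+km)/q\big)=\psi(-\bar ak^2/q)\sum_{m\bmod q}\psi(am^2/q).$$
The last sum has modulus $[q]^{1/2}$, because $2a$ is invertible modulo $q$. With $t_k=(k-q\ell)/L$, Poisson summation yields
$$|S_y|=\frac{[N_y]}{[q]^{1/2}}\Big|\sum_{k\in\mathcal O}\psi\Big(-\frac{\bar ak^2+k(\xi-\beta)}q\Big)\int w_1(z)\,\psi\Big(\mu N_y^3\big((1+z)^3-3t_k(1+z)\big)\Big)dz\Big|.$$

Apply Lemma 5 at each place, with
$$\phi=\tfrac12z^2+\tfrac16z^3,\qquad\lambda=6\mu N_y^3,\qquad u=\tfrac12(t_k-1),\qquad r=\tfrac1{10},\qquad\rho=\tfrac1{40}.$$
Here $|\lambda|\asymp H^2$ and $6\phi^*((t-1)/2)=-2t^{3/2}+3t-1$. Up to a constant, the term with index $j=(j_v)$ therefore has phase $-2\mu N_y^3(t_k-2j)^{3/2}$.

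The coefficients in $j$ are summable. So it suffices to fix one $j$, common to all $y$, and prove bounds uniform in $j$.

Choose $k_0\in\mathcal O$ with $\kappa:=k_0-q\ell-2jL=O(1)$. Put $k=k_0+h$ and $t=h/L$, so that $t_k-2j=t+\kappa/L$. Expand the power $3/2$ to first order in $\kappa/L$. The error in the phase is $O(H^2/|L|^2)=O(1)$, as are its derivatives, so it can be absorbed in the weight.

The contribution to $S_y$ is thus
$$\ll[R/Y]^{1/2}\Big|\sum_hw_y(t)\,\psi(x_1h+x_2h^2+x_3t^{3/2}+x_4t^{1/2})\Big|,$$
where $w_y$ is a weight supported in $|t-1|\le\frac15$, and
$$x_1=-\frac{2\bar ak_0+\xi-\beta}q,\qquad x_2=-\frac{\bar a}q,\qquad x_3=-2\mu N_y^3,\qquad x_4=\frac{3\kappa x_3}{2L}.\tag{11}$$

We have $|x_3|\asymp H^2\ll|L|^2$ and $|x_4|\ll|L|$. Apply Lemma 9 with $p=12$ and $\operatorname{vol}\mathcal U\asymp[L]^{-3}$. Proposition 8 and (10) give
$$\Big(\sum_{y\in\mathcal Y}|S_y|\Big)^{12}\lessapprox[R/Y]^6[W/Y^2]^{10}[HY]^{12+\varepsilon}\mathcal B\lessapprox Y^{-13n}[M^6T^3W^{-5}]\,\mathcal B.\tag{12}$$
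Here $\mathcal B$ is the number of coincident pairs in Lemma 9, maximized over $j$.

**Proposition 11.** *In the upper range $\mathcal B\lessapprox[W]$. In the lower range $\mathcal B\lessapprox[W]+[P^2M^{-1/7}]$.*

This implies (9). Indeed, $T^3W^{-4}\le T^{13/7}$ in both ranges. In the lower range,
$$T^3W^{-5}P^2M^{-1/7}=T^{5/2-23\alpha/14}\le T^{13/7},$$
because $\alpha\ge\frac{11}{28}>\frac9{23}$. Take twelfth roots in (12) and sum over $Y$.

It remains to prove Proposition 11.

### 6.3. The matrix of a coincidence

Let $y,y'$ be a coincident pair. Primes on $a,q,\xi,\ell,k_0,\kappa,\bar a$ denote the data attached to $y'$.

By the condition on $x_2$, we may change $\bar a'$ modulo $q'$ so that $|\bar a/q-\bar a'/q'|\le2c|L|^{-2}$. Complete $\left(\begin{smallmatrix}4a&*\\q&\bar a\end{smallmatrix}\right)$ and its primed version to elements of $\mathrm{SL}_2(\mathcal O)$. Their quotient is a matrix in $\mathrm{SL}_2(\mathcal O)$ with
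$$\begin{pmatrix}A&B\\C&D\end{pmatrix}\begin{pmatrix}4a\\q\end{pmatrix}=\begin{pmatrix}4a'\\q'\end{pmatrix},\qquad C=q'\bar a-q\bar a'=O(cR^2/H^2).\tag{13}$$
The matrix and $y$ determine $\xi'$, and so leave $O(1)$ choices for $y'$.

We have $x_3^2=\frac{4L^3}{9\tau}(\xi/q)^3$ and $aq=-\frac\tau2(q/\xi)^2$. The ratio of $\xi'/q'$ to $\xi/q$ is close to $1$. Hence the condition on $x_3$ gives
$$a'q'=aq\,(1+O(H^{-2})).\tag{14}$$

**The case $C\ne0$.** For small $c$, (13) excludes this case in the lower range.

In the upper range, fix one of the $\lessapprox1$ dyadic classes $|C|\asymp X$, where $X\ll R^2/H^2$. Put $u=4a/q$. From
$$D=q'/q-Cu,\qquad A=q/q'+4Ca'/q'$$
we get $A,D=O(1+XP)$. There are $O([X])$ choices of $C$ and $O([1+XP])$ choices of $A$. These determine $D$ modulo $C$, which leaves $\lessapprox[1+XP]/[X]$ choices of $D$. So there are $\lessapprox[1+XP]^2$ matrices.

For a fixed matrix consider the polynomial $\Pi(u)=(Au+B)(Cu+D)-u$. By (13) and (14),
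$$\Pi(u)=O(P/H^2),\qquad|\Pi'(u)|=|2C(Au+B)|\asymp XP.$$
Expanding $\Pi'/\Pi$ in partial fractions shows that, at each place, $u$ lies within $O(1/(XH^2))$ of one of at most two complex roots. Also $u=4\theta_y+O(R^{-2})$, and at each place the values of $\theta_y$ are $\gg R^{-2}$ apart. So there are $O([\min(W,R^2/(XH^2))])$ choices of $y$.

At every place,
$$(1+XP)^2\min\Big(W,\frac{R^2}{XH^2}\Big)\ll W+\frac{XP^2R^2}{H^2}\ll W+\frac{W^2}{H^4}\ll W.$$
Thus this case contributes $\lessapprox[W]$.

**The case $C=0$.** Now $D=q'/q$ lies in $\mathcal O$ and $|D-1|<1$, so $D=1$. Hence $q'=q$ and $\bar a'=\bar a$. Since $4$ is invertible modulo $q$, we have $a'=a+bq$ with $b\in\mathcal O$. By (14), $b=O(P/H^2)$.

Each $b$ contributes $O([W])$ pairs. This settles the upper range, and also the term $b=0$ in the lower range.

### 6.4. The lower range with $b\ne0$

We now use the conditions on $x_1$ and $x_4$. They force a lattice point to lie near a resonance curve in the sense of Huxley.

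The conditions on $x_3$ and $x_4$ give $\kappa'-\kappa=O(Y/H)$. Hence
$$\ell'-\ell=(k_0'-k_0)/q+O(1/N).$$
The condition on $x_1$ gives $\xi'-\xi=d+O(1)$ for some $d\in\mathcal O$ with $d\equiv-2\bar a(k_0'-k_0)\pmod q$. Therefore
$$\ell'-\ell+2ad/q\in\mathcal O+O(1/N).$$

Put $G(x)=f'(x+d)-f'(x)-2bx$. Taylor expansion at $\xi'$, using $|f'''|\asymp N^{-2}$, shows that
$$\ell'-\ell+2ad/q=G(\xi)-2bd+2b\beta+O(N^{-2}).$$
Also $f''(\xi')-f''(\xi)=2b$. We conclude that
$$G(\xi)+2b\beta\in\mathcal O+O(1/N),\qquad G'(\xi)=O(N^{-2}).\tag{15}$$

Fix $b$, and put $d_0=b\omega^3/\tau$ and $\Delta=\max(1,|d_0|)$. Then
$$|d_0|\asymp|b|N^2\ll W,\qquad|b\omega|\asymp|d_0|P,\qquad d=d_0(1+O(r_0))+O(1).$$
We eliminate $\xi$ from (15), one place at a time.

*Places with $|d_0|\ge1/r_0$.* Write $d=d_0(1+z)$, $\xi=\omega\zeta$ and $\varrho=d_0/\omega$. Then $z$ and $\zeta-1$ are $O(r_0)$, while $\varrho=O(1/N)$. We have
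$$G(\xi)=-b\omega\,\Gamma(\zeta,z),\qquad\Gamma(\zeta,z)=\frac{1+z}{\zeta(\zeta+\varrho(1+z))}+2\zeta.$$
When $\varrho=0$, the function $\Gamma$ has a nondegenerate critical point at $\zeta=(1+z)^{1/3}$. The implicit function theorem gives a critical point $\zeta_0(z)$ for small $\varrho$. Its critical value is holomorphic on a fixed disc and satisfies
$$\Gamma_0(z)=3(1+z)^{1/3}+O(1/N).$$

By (15), $\partial_\zeta\Gamma=O(1/\Delta)$. Hence $\zeta=\zeta_0(z)+O(1/\Delta)$ and $\Gamma=\Gamma_0(z)+O(\Delta^{-2})$. Define $\Theta(d)=-b\omega\Gamma_0(z)$ at this place. Then $G(\xi)=\Theta(d)+O(P/\Delta)$.

*Places with $|d_0|<1/r_0$.* Here $\Delta\asymp1$, $d=O(1/r_0)$ and $G(\xi)=O(P)$. Put $z=r_0^2d$ and $\Theta(d)=3P(1+z)^{1/3}$. Again $z=O(r_0)$ and $G(\xi)=\Theta(d)+O(P/\Delta)$.

Two conclusions follow. First, $b$ and $d$ confine $\xi$ to a box of sides $O(M/\Delta)$, which leaves $O([W/\Delta])$ choices of $y$. Second, since $1/N\ll P/\Delta$,
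$$\Theta(d)+2b\beta\in\mathcal O+O(P/\Delta).\tag{16}$$

To count the solutions $d$ of (16), put $U=M^{1/7}\Delta/W$, so that $P/\Delta\le1/U$. Choose a nonnegative Schwartz function $\Omega$ that is at least $1$ on a large fixed box and has Fourier support in the unit box. Majorize the condition (16) by $\sum_{m\in\mathcal O}\Omega(U(\Theta(d)+2b\beta-m))$. By Poisson summation, the number of solutions is
$$\ll[U]^{-1}\sum_{k\in\mathcal O,\ |k|\le U}\Big|\sum_{d\in\mathcal O}w_2(z)\,\psi(k\Theta(d))\Big|,$$
where $w_2\ge0$ is a weight supported in $z=O(r_0)$ that majorizes the range of $z$.

The term $k=0$ contributes $O([\Delta/U])=O([WM^{-1/7}])$.

There are $O([U])$ other terms. Proposition 6 applies to each of them with $s=\frac53$, provided $r_0$ is small and $T_0$ is large. The parameters satisfy
$$X\asymp[\Delta],\qquad[\Delta]\ll Z\ll[M^{1/7}WP].$$
The pair $(\frac16,\frac23)$ bounds each inner sum by
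$$\lessapprox[M^{1/7}WP]^{1/6}[W]^{1/2}=[WM^{-1/7}],$$
where we used $P=W^2/M$. So (16) has $\lessapprox[WM^{-1/7}]$ solutions.

Finally, $\Delta$ lies in $\lessapprox1$ dyadic classes, and each class arises from $O([\Delta/N^2])$ nonzero values of $b$. The total contribution is
$$\lessapprox[\Delta/N^2]\,[W/\Delta]\,[WM^{-1/7}]=[P^2M^{-1/7}].$$
This proves Proposition 11, and with it Theorem 1. ∎

## 7. Proofs of Theorem 2 and Corollary 3

We quote Vinogradov's mean value theorem over number fields, due to Wooley [Wo, §15].

**(W)** *Let $r\ge2$ and $s=r(r+1)/2$. The system*
$$\sum_{i\le s}h_i^j=\sum_{i\le s}h_i'^{\,j}\qquad(1\le j\le r)$$
*has $O_{K,r,\varepsilon}(N^{ns+\varepsilon})$ solutions in integers of $K$ all of whose conjugates are $O(N)$.*

*Proof of Theorem 2.* We adapt the argument of [HB2]. In Lemma 4 all $T_v$ are now $\asymp|t|$, which we may assume large. So we may treat $T$ and $M$ as scalars.

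Let $k\ge4$ and $\alpha\ge1/(k-1)$, and put $N=MT^{-1/k}$. Average (2) over shifts $x\mapsto x+h$, using a nonnegative weight supported in $|h/N-1|\le\frac15$. Expand $f(x+h)$ to degree $k-1$. Since $T(N/M)^k=1$, the remainder can be absorbed in the weight.

Apply Lemma 9 with $L=N$, $r=k-1$, $r'=0$ and $p=k(k-1)$, to the $O(M^n)$ points $(f^{(i)}(x)/i!)_{1\le i<k}$.

The last coordinate is a constant multiple of $\tau x^{1-k}$. It is $O(1)$, and its derivative has size $\asymp N^{-k}$. Given $x$, a coincidence therefore confines $x'$ to $O(1)$ boxes of side $O(N)$. Thus $\mathcal B\ll(MN)^n$.

We have $\operatorname{vol}\mathcal U\asymp N^{-np/2}$, and (W) bounds the integral by $O(N^{np/2+\varepsilon})$. Hence
$$(N^n|S|)^p\lessapprox M^{n(p-2)}(MN)^nN^{np},$$
which gives
$$|S|\lessapprox M^nT^{-n/(k^2(k-1))}.$$

For $\alpha\le\varepsilon$ use the trivial bound. Otherwise choose $4\le k\ll_\varepsilon1$ with $\frac1{k-1}\le\alpha\le\frac1{k-2}+\varepsilon$. Put $a=1/(k-2)$ and $\eta=1-\sigma$. Since $k^2(k-1)\le6(k-2)^3$,
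$$M^{-n\sigma}|S|\lessapprox T^{n(a\eta-a^3/6)}.$$
Young's inequality gives $a\eta-a^3/6\le\frac{2\sqrt2}3\eta^{3/2}\le\eta^{3/2}$. Lemma 4 completes the proof. ∎

*Proof of Corollary 3.* Suppose $\zeta_K(\sigma+it)\ll(1+|t|)^{\mu+\varepsilon}$. Apply Perron's formula at height $U\le x$ and move the contour to the line $\sigma$, using convexity on the horizontal segments. The error in (1) is then $O(x^\varepsilon(x/U+x^\sigma U^\mu))$. So $\delta=(1-\sigma)/(1+\mu)$ is admissible.

Theorem 1 gives $\delta=42/(13n+84)$, which is the larger of the two claimed values for $2\le n\le5$. For $n\ge6$, apply Theorem 2 with $1-\sigma=(2/n)^{2/3}$. Then $\mu=2$ and $\delta=\frac13(2/n)^{2/3}>\frac12n^{-2/3}$. ∎
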